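\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\bxi}{\bar\xi}
\newcommand{\bV}{\dot{\bar\xi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arcosh}{arcosh}

\title[Dynamical friction in the Vlasov--Poisson equation]{Chandrasekhar's dynamical friction for a small point mass in the Vlasov--Poisson equation}
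\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a point mass $m$ that moves inside a self-gravitating stellar system governed by the nonlinear Vlasov--Poisson equation in three dimensions, without screening or softening. We prove that, as $m\to0$ on a fixed time interval, the point mass feels a drag of size $m\log(1/m)$ given by Chandrasekhar's formula, provided almost no star meets its unperturbed orbit twice. Under a quantitative form of this condition we also find the term of order $m$, which leaves no free cutoff in the Coulomb logarithm. The stellar system may be large, time dependent and without symmetry. Both conditions hold for all orbits up to an explicit dynamical time, and on arbitrarily long intervals for all non-radial orbits in the Plummer sphere.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A massive body that travels through a galaxy deflects the stars it passes and is pulled back by their wake. This effect, called dynamical friction, is the standard explanation for the sinking of black holes and satellites towards galactic centers \cite[Section 8.1]{BT}. If the stars are described by a distribution function $f(t,x,v)\ge0$ on $\R^3\times\R^3$ and the body by a point mass $m$ at $\xi(t)$, the equations of motion are
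\begin{equation}\label{VP}\tag{VP}
\begin{gathered}
\partial_tf+v\cdot\nabla_xf+\big(E+mK(x-\xi(t))\big)\cdot\nabla_vf=0,\qquad \ddot\xi=E(t,\xi),\\
E=K*\rho,\qquad \rho=\int f\,dv,\qquad K(x)=-\frac{x}{|x|^3}.
\end{gathered}
\end{equation}
For $m=0$ they describe a solution $\bar f$ of the usual Vlasov--Poisson equation, with field $\bar E$, and a test particle $\bxi$ that moves in this field. Chandrasekhar \cite{Ch} predicted in 1943 that for $m>0$ the body has the additional acceleration $m\log(b_{\max}/b_{\min})\,\cC(t)$, where
\begin{equation}\label{eq:C}
\cC(t)=4\pi\int_{\R^3}F_t(u)\frac{u}{|u|^3}\,du,\qquad F_t(u)=\bar f\big(t,\bxi(t),\bV(t)+u\big).
\end{equation}
His argument adds up independent two-body encounters in an infinite homogeneous medium without self-gravity. The sum diverges, and the largest impact parameter $b_{\max}$ in the \emph{Coulomb logarithm} has to be chosen by hand.

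In this article we derive the formula from \eqref{VP}. We measure the friction by the part of the change in velocity that the background field does not account for,
\begin{equation}\label{eq:P}
P_m(t)=\dot\xi(t)-\dot\xi(0)-\int_0^t\bar E(s,\xi(s))\,ds.
\end{equation}
We first state the result in two concrete situations. The general version is Theorem \ref{thm:main}.

\begin{thm}\label{thm:intro}
Assume one of the following.
\begin{itemize}
\item[(a)] $\bar f$ is any solution with data in $C^2_c(\R^6)$, $\bxi$ is any test orbit, and $T^2\|\nabla\bar E\|_{L^\infty([0,T]\times\R^3)}<\pi^2$.
\item[(b)] $\bar f$ is a spherical polytrope with exponent $2<k<7/2$ or the Plummer sphere, $\bxi$ has nonzero angular momentum, and $T>0$ is arbitrary.
\end{itemize}
Give \eqref{VP} the initial data of $(\bar f,\bxi)$, with the stars within distance $m$ of the body removed.
\begin{enumerate}
\item[(i)] (Existence) For small $m$ there is a Lagrangian solution on $[0,T]$.
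\item[(ii)] (Chandrasekhar's formula) For all such solutions, uniformly on $[0,T]$,
\[
P_m(t)=m\log\frac1m\,\Big(\int_0^t\cC(s)\,ds+o(1)\Big),\qquad m\to0.
\]
\item[(iii)] (Coulomb logarithm) In case (a), and for the Plummer sphere in case (b),
\begin{equation}\label{eq:twoterm}
P_m(t)=4\pi m\int_0^t\!\!\int_{\R^3}F_s(u)\frac{u}{|u|^3}\log\frac{|u|^2}{m}\,du\,ds+m\cR(t)+o(m),
\end{equation}
where $\cR$ is independent of $m$ and is determined by the linearization of \eqref{VP}, see \eqref{eq:R}.
\end{enumerate}
\end{thm}

Here a polytrope is a compactly supported steady state $\bar f=c\,(e_0-\frac12|v|^2-\phi(|x|))_+^k$ with $\bar E=-\nabla\phi$. The Plummer sphere has the same form with $k=7/2$, $e_0=0$ and $\phi(r)=-(1+r^2)^{-1/2}$, see \cite{BT,Rein}. We add four comments.
\begin{enumerate}
\item (Singular interaction) The point mass is attractive, moves freely and is immersed in the stars. Near-collisions, bound stars and the self-gravity of the wake are all present. No smallness or stability assumption is made on $\bar f$.
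\item (The two orders) The leading term is local. If $\bar f$ depends on $v$ only through $|v|$, Newton's shell theorem turns \eqref{eq:C} into the familiar expression
\[
\cC=-16\pi^2\frac{\bV}{|\bV|^3}\int_0^{|\bV|}\bar f(t,\bxi,\sigma)\,\sigma^2\,d\sigma .
\]
In \eqref{eq:twoterm} the lower cutoff $b_{\min}=m/|u|^2$ comes from the nonlinear two-body motion. The upper cutoff is replaced by $\cR$, which contains the geometry, history and collective response of the galaxy.
\item (Repeated encounters) Assumptions (a) and (b) guarantee that almost no star meets the test orbit twice. Some condition of this kind is to be expected: in a harmonic potential all orbits through a point refocus, and simulations show that Chandrasekhar's formula fails in cores of constant density \cite{Read}. Without such a condition we prove only the bound $P_m=O(m\log(1/m))$.
\item (Scope) The time interval is fixed as $m\to0$. We do not follow the body for the time of order $1/(m\log(1/m))$ that it needs to sink to the center. We also do not prove uniqueness; the asymptotics hold for every Lagrangian solution.
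\end{enumerate}

\paragraph{\bf Context.}
Without a point mass, global classical solutions were constructed in \cite{LP,Pf}. With repulsive point charges, strong solutions were obtained in \cite{MMP}, and weak and Lagrangian solutions in \cite{CLS,DMS}. For the attractive case we refer to the existence results \cite{CMMP,CZW}. The long-time behavior of a small amount of gas around a point charge of fixed size was found in \cite{PW,PWY} for the repulsive sign, and in \cite{KW} for the attractive sign in radial symmetry. Our regime is the opposite one, since here the gas is large and the point mass is small.

The closest rigorous result is due to H\"ofer and Winter \cite{HW}. They justify the stopping power law $\dot V\sim-|V|^{-3}V$ for a charge in an initially homogeneous plasma. Their theorem covers long times, which ours does not. It assumes that the plasma interaction is screened, that the potential of the charge is smooth, and that the charge is faster than all particles of the background. The first two assumptions cut off the Coulomb logarithm at both ends. Stationary screening of a point charge is studied in \cite{AW}.

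In the physics literature, friction in finite systems has been computed from orbital resonances \cite{TW}, from the self-gravitating linear response \cite{We}, with position dependent cutoffs \cite{JP}, and recently by effective field theory \cite{MRW}. These are formal calculations. We are not aware of an earlier proof of Chandrasekhar's formula from \eqref{VP}.

\subsection{The setting}\label{sec:setting}
Fix $T>0$. A \emph{background} is a solution $\bar f\ge0$ of \eqref{VP} with $m=0$ such that
\begin{equation}\label{eq:background}
\bar f\in C^2_b([0,T]\times\R^6)\cap L^\infty_tL^1_{x,v},\qquad \sup_{\supp\bar f}|v|<\infty,\qquad |\nabla_v\bar f|\le C(1+|x|)^{-2}.
\end{equation}
All $\bar f$ in Theorem \ref{thm:intro} are backgrounds. The field $\bar E$ and its gradient are bounded and continuous, and we fix $\Gamma>0$ such that $\nabla\bar E$ has operator norm at most $\Gamma^2$. We write $\bar X(\tau;t,x,v)$ for the solution of $\ddot X=\bar E(\tau,X)$ with position $x$ and velocity $v$ at time $t$. The test orbit $\bxi$ is one of these solutions. For $m>0$ we allow any measurable data with
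\begin{equation}\label{eq:data}
(\xi,\dot\xi)(0)=(\bxi,\bV)(0),\qquad \bar f(0)\ind_{\{|x-\xi(0)|\ge2m\}}\le f(0)\le\bar f(0)\ind_{\{|x-\xi(0)|\ge m\}}.
\end{equation}
The hole removes a mass $O(m^3)$ and keeps the binding energies to the point mass bounded.

In the variables $y=x-\xi(t)$, $w=v-\dot\xi(t)$ the characteristics of \eqref{VP} solve a perturbed Kepler problem,
\begin{equation}\label{eq:char}
\dot y=w,\qquad \dot w=mK(y)+G(t,y),
\end{equation}
with $G(t,y)=E(t,\xi(t)+y)-E(t,\xi(t))$.

\begin{defi}
A pair $(f,\xi)$ is a \emph{Lagrangian solution} on $[0,T]$ if
\begin{itemize}
\item $\rho\in L^\infty_tL^1_x$ is bounded on $\{|x-\xi(t)|\ge\eps\}$ for each $\eps>0$, and $E\in C([0,T];C_b(\R^3))$;
\item $\ddot\xi=E(t,\xi)$, and $f$ is transported by the flow of \eqref{eq:char}.
\end{itemize}
By Lemma \ref{lem:flow} this flow is defined almost everywhere and preserves Lebesgue measure.
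\end{defi}

Consider a background star that passes through $\bxi(t)$ with relative velocity $u$. Its distance from the test particle at an earlier time $\tau$ is
\[
D(\tau;t,u)=\big|\bar X\big(\tau;t,\bxi(t),\bV(t)+u\big)-\bxi(\tau)\big|.
\]
We have $\partial_\tau^2D\ge-\Gamma^2D$ where $D>0$, so Sturm's comparison theorem gives
\begin{equation}\label{eq:sturm}
D(t-s;t,u)\ge |u|\,\Gamma^{-1}\sin(\Gamma s),\qquad 0\le s\le\min\{t,\pi/\Gamma\}.
\end{equation}
For $\delta\ge0$ we define two subsets of $[0,T]\times\R^3$,
\begin{align*}
\sN_\delta&=\{(t,u):\ D(\tau;t,u)\le\delta\text{ for some }0\le\tau\le t-1/\Gamma\},\\
\sS_\delta&=\big\{(t,u):\ \dist\big((\bxi(t),\bV(t)+u),\supp\bar f(t)\big)\le\delta\big\}.
\end{align*}

\begin{defi}
The test orbit is \emph{non-recurrent} if $\sN_0\cap\sS_0$ has Lebesgue measure zero. It is \emph{strongly non-recurrent} if for each $U>0$ there are $C,\alpha>0$ such that $|\sN_\delta\cap\{|u|\le U\}|\le C\delta^\alpha$ for all $\delta>0$.
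\end{defi}

\subsection{Overview and ideas of proof}
At a fixed distance from the body, $(f-\bar f)/m$ converges to the solution of a linear equation. The force exerted by this limit diverges logarithmically at the body, so a neighborhood of the body has to be treated nonlinearly.

\subsubsection{Encounters}
We label each fast passage of a star by its time of closest approach and by the asymptotic velocity and impact vector of the Kepler hyperbola that is tangent to the trajectory at that time. Asymptotic velocities were used as coordinates for the Vlasov--Poisson equation near a point charge in \cite{PW,PWY,KW}. We use them for one passage at a time. Liouville's theorem gives the exact flux of encounters in these labels, and it differs only slightly from the Keplerian flux. No bound on derivatives of the flow is needed. The energy of a star relative to the moving body is used as in \cite{CMMP,MMP}.

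\subsubsection{Stability}
An encounter with angular momentum $\ell$ changes the velocity of the star by $O(m/\ell)$. The function $1/\ell$ lies in weak $L^2$ with respect to the flux. This shows that $f-\bar f=O(m)$ in $L^{3/2}$, with no logarithmic loss. In particular, the self-gravity of the wake enters only at order $m$.

\subsubsection{The force}
The pull of the nearby stars splits into three parts. The first pairs the pull of a star with its deflection during the same encounter. It is close to the force of an exact Kepler wake, which we compute. The second comes from slow and bound stars and is negligible. The third pairs an encounter with the earlier history of the star. Non-recurrence is used only for this part.

\subsection{Main result}
The linear response $\gamma$, with density $\rho_\gamma=\int\gamma\,dv$, solves
\begin{equation}\label{eq:lin}
\partial_t\gamma+v\cdot\nabla_x\gamma+\bar E\cdot\nabla_v\gamma+\big(K*\rho_\gamma+K(x-\bxi)\big)\cdot\nabla_v\bar f=0,\qquad\gamma(0)=0.
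\end{equation}
By Lemma \ref{lem:lin} there is exactly one solution in $L^\infty_tL^{3/2}_{x,v}$ with bounded velocity support. Let
\begin{equation}\label{eq:chi}
\chi(\sigma)=\min\big\{1,\big(1-\tfrac12\log(2\sigma)\big)_+\big\},\qquad\chi_R(y)=\chi(|y|/R).
\end{equation}
Thus $\chi_R=1$ for $|y|\le R/2$ and $\chi_R=0$ for $|y|\ge4R$. The profile is chosen so that $\int-\chi'(\sigma)\log(2\sigma)\,d\sigma=1$. We set
\begin{equation}\label{eq:R}
\cR_R(t)=\int_0^t\Big[\int\big((1-\chi_R)K\big)(\bxi(s)-x)\,\rho_\gamma(s,x)\,dx-\cC(s)\log\frac1R\Big]ds,\qquad \cR=\lim_{R\to0}\cR_R .
\end{equation}

\begin{thm}\label{thm:main}
Let $\bar f$ be a background on $[0,T]$ and $\bxi$ a test orbit. There is $m_0>0$ such that the following holds for $0<m\le m_0$ and data as in \eqref{eq:data}.
\begin{enumerate}
\item[(i)] There is a Lagrangian solution on $[0,T]$. Every Lagrangian solution satisfies
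\[
\|f-\bar f\|_{L^{3/2}}+\|E-\bar E\|_{L^3}\le Cm,\qquad |P_m|+|\xi-\bxi|+|\dot\xi-\bV|\le Cm\log\frac1m .
\]
\item[(ii)] If $\bxi$ is non-recurrent, then $P_m(t)=m\log\frac1m\,\big(\int_0^t\cC\,ds+o(1)\big)$.
\item[(iii)] If $\bxi$ is strongly non-recurrent, then the limit in \eqref{eq:R} exists in $C([0,T])$ and \eqref{eq:twoterm} holds.
\end{enumerate}
The bounds and the error terms are uniform in $t\in[0,T]$, in the data and in the choice of solution.
\end{thm}

Theorem \ref{thm:intro} follows from this and the next proposition.

\begin{pro}\label{pro:rec}
\begin{enumerate}
\item[(i)] If $\Gamma T<\pi$, every test orbit is strongly non-recurrent.
\item[(ii)] If $\bar E$ is independent of time, spherically symmetric and real analytic on $\R^3$, every test orbit with nonzero angular momentum is strongly non-recurrent.
\item[(iii)] In a polytrope with $2<k<7/2$, every test orbit with nonzero angular momentum is non-recurrent.
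\item[(iv)] Suppose that $\{v:\bar X(\tau;t,x,v)=x'\}$ is a null set for all $\tau<t$ and all $x,x'$. Then the test orbit is non-recurrent for almost every initial position and velocity.
\end{enumerate}
\end{pro}

\paragraph{\bf Organization of the paper.}
Section \ref{sec:kepler} treats the Kepler problem and its perturbation \eqref{eq:char}. In Section \ref{sec:field} we estimate the gravitational field, construct solutions and identify the linear response. Section \ref{sec:force} computes the force on the point mass and completes the proof of Theorem \ref{thm:main}. Proposition \ref{pro:rec} is proved in Appendix \ref{sec:app}.

\subsection{Notations}
We write $a\lesssim b$ for $a\le Cb$. Constants never depend on $m$ or on the radius $R$. Dependence on the parameter $M$ introduced below is shown by a subscript. The Lebesgue measure of a set $B$ is $|B|$. We denote the weak $L^2$ space by $L^{2,\infty}$. It is normable, and rearrangement gives
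\begin{equation}\label{eq:weak}
\int|g|\,n\lesssim\|g\|_{L^{2,\infty}}\|n\|_{L^1}^{1/2}\|n\|_{L^\infty}^{1/2},\qquad n\ge0.
\end{equation}
A function of $(t,x,v)$ keeps its name when it is written in the variables $(t,y,w)$. Finally,
\[
h=\frac12|w|^2-\frac m{|y|},\qquad k_R(y)=\chi_R(y)\frac{y}{|y|^3}.
\]

\section{Kepler dynamics and encounters}\label{sec:kepler}

\subsection{Hyperbolic orbits and their wake}
Let $G=0$. An orbit with $h>0$ and $y\times w\ne0$ is determined by its incoming velocity $u=\lim_{s\to-\infty}w(s)$ and its impact vector $b\perp u$, where $b\times u=y\times w$. We denote it by $(y^0,w^0)(s)$, with closest approach at $s=0$. Put
\[
\ell=|b||u|,\qquad a=m/|u|^2,\qquad q=|y^0(0)|.
\]
Then $h=|u|^2/2$ and
\begin{equation}\label{eq:kepler}
\ell^2=|u|^2(q^2+2aq),\qquad |y^0(s)|^2\ge q^2+|u|^2s^2,\qquad\int_\R\frac{ds}{|y^0|^2}\le\frac{2\pi}{\ell}.
\end{equation}
The two inequalities hold because $\frac d{ds}(y^0\cdot w^0)=|u|^2+m/|y^0|$ and because $\ell/|y^0|^2$ is the angular velocity.

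On $\{h>0,\ y\times w\ne0\}$ the variables $(s,u,b)$ are smooth coordinates, and
\begin{equation}\label{eq:liouville}
dy\,dw=|u|\,ds\,db\,du=\ell\,|u|\,ds\,d\ell\,d|u|\,dO .
\end{equation}
Here $db$ is area measure on $u^\perp$, and $dO$ is the Haar measure of mass $8\pi^2$ for the orthonormal frame defined by $(u,b)$. Indeed, in polar coordinates $dy\,dw=dr\,dw_r\,\ell\,d\ell\,dO'$, where $O'$ is the frame defined by $(y,w)$. For fixed $\ell$ we have $dr\,dw_r=ds\,dh=|u|\,ds\,d|u|$; this is the statement that the action-angle variables $(|u|s,|u|)$ of \cite[Section 2]{KW} are canonical. The frames $O$ and $O'$ differ by a rotation that depends only on $(s,\ell,|u|)$, which proves \eqref{eq:liouville}.

The next lemma gives the force of a steady wake. The function $\Theta$ in its proof is known in the physics literature, see \cite{HOTW}.

\begin{lem}\label{lem:wake}
Let $F$ be bounded and compactly supported. Then
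\[
\int k_R(y^0)\big(F(u)-F(w^0)\big)|u|\,ds\,db\,du=4\pi m\int F(u)\frac u{|u|^3}\log\frac{R|u|^2}m\,du+O\big(m(m/R)^{1/4}\big),
\]
with a constant that depends only on $\|F\|_{L^\infty}$ and the radius of the support.
\end{lem}

\begin{proof}
Both terms on the left converge absolutely, by \eqref{eq:kepler} and \eqref{eq:liouville}. The term with $F(w^0)$ equals $\int_{\{h>0\}}k_R(y)F(w)\,dy\,dw$, which vanishes because $k_R$ is odd.

For the other term, first replace $\chi_R$ by $\ind_{\{|y|<R\}}$. Let $\beta=|b|/a$, $e=\sqrt{1+\beta^2}$ and $\sigma=R/a$. The orbit is $|y^0|=a\beta^2/(1+e\cos\vartheta)$, where $\vartheta$ is the angle from the unit vector $p=y^0(0)/q$, and $p\cdot u=|u|/e$. It enters the ball $\{|y|<R\}$ if $\beta<\beta_*:=\sqrt{\sigma^2+2\sigma}$. It is then inside for $|\vartheta|<\vartheta_*$, where $1+e\cos\vartheta_*=\beta^2/\sigma$. Hence
\[
\int_{\{|y^0|<R\}}\frac{y^0}{|y^0|^3}\,ds=\frac{2\sin\vartheta_*}{\ell}\,p,\qquad \sin\vartheta_*=\frac{\beta\sqrt{\beta_*^2-\beta^2}}{\sigma e}.
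\]
Integration against $|u|\,db$ gives $4\pi m\,u|u|^{-3}\,\Theta(R/a)$, where
\[
\Theta(\sigma)=\frac1\sigma\int_0^{\beta_*}\frac{\beta\sqrt{\beta_*^2-\beta^2}}{1+\beta^2}\,d\beta=\frac{(1+\sigma)\arcosh(1+\sigma)-\sqrt{\sigma^2+2\sigma}}{\sigma}.
\]
We have $|\Theta(\sigma)-\log(2\sigma)+1|\lesssim\sigma^{-1/4}$ for all $\sigma>0$. Now write $\chi_R=\int-\chi'(\sigma)\ind_{\{|y|<\sigma R\}}\,d\sigma$. The normalization of $\chi$ gives the main term. The error is bounded as claimed since $|u|^{-5/2}$ is locally integrable.
\end{proof}

\subsection{The perturbed flow}
In the rest of this section $0<m\le1/4$ and $A\ge1$. We assume that $|G|\le A$, that $G$ is continuous on $[0,T]\times\R^3$, and that it is locally log-Lipschitz in $y\ne0$, uniformly in $t$. We set $G=0$ for $t\notin[0,T]$. Constants may depend on $A$ and on an upper bound for $T$, but not on the modulus of continuity of $G$.

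By Osgood's theorem \eqref{eq:char} has a unique local flow on $\{y\ne0\}$. It preserves measure, as one sees by mollifying $G$. Along it,
\begin{equation}\label{eq:virial}
\dot h=w\cdot G,\qquad\frac d{dt}(y\cdot w)=\frac12|w|^2+h+y\cdot G .
\end{equation}
Polar coordinates in $w$ give, for $\eta>0$ and $k=0,1,2$,
\begin{equation}\label{eq:vol}
\int_{\{|h|\le\eta\}}|w|^k\,dw\lesssim\eta\Big(\eta+\frac m{|y|}\Big)^{\frac{k+1}2},\qquad\iint_{\{h\le-\sqrt m\}}|w|^k\,dy\,dw\lesssim m^{\frac{9+k}4}.
\end{equation}

\begin{lem}\label{lem:flow}
\begin{enumerate}
\item[(i)] For each $H_0>0$ there is $H=H(H_0,A,T)\ge H_0$ with the following property. A trajectory with $|h|\le H_0$ at one time has $|h|\le H$ at all times, and one with $h\le H_0$ at one time has $h\le H$ at all times.
\item[(ii)] Let $0<r\le\min\{1,\eta\}$. The trajectories that meet $\{|y|\le r,\ |h|\le\eta\}$ during $[0,T]$ form a set of measure $\lesssim\eta r(\eta r+m)$.
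\item[(iii)] Almost every trajectory exists for all $t\in\R$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take a compact interval of existence in $[0,T]$ and let $H_1$ be the maximum of $|h|$ on it. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We have $|\zeta(|y|)\,y\cdot w|\lesssim\sqrt{1+H_1}$, and $|w|^2\le2H_1+2$ where $|y|\ge1$. Integrating the derivative of $\zeta(|y|)\,y\cdot w$ and using \eqref{eq:virial} therefore gives
\begin{equation}\label{eq:action}
\int|w|^2\,dt\lesssim1+H_1 .
\end{equation}
So $H_1\le H_0+C\sqrt{1+H_1}$, which bounds $H_1$. For the second claim, note that a trajectory on which $h$ exceeds $H_0$ passes through $h=H_0$.

(ii) Let $\psi=\zeta(|y|/r)\zeta(h/\eta)$. On the trajectories in question $1\le\psi|_{t=0}+\int|\dot\psi|\,dt$, and $|\dot\psi|\lesssim|w|/r$ on the support of $\psi$. Integrate over the initial data and use \eqref{eq:vol}.

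(iii) By (i), a trajectory can only end by approaching $y=0$ with $|h|$ bounded. The proof of (ii) applies to any bounded time interval and any initial time. Let $r\to0$ with $\eta$ fixed.
\end{proof}

We write $Z=(Y,W)(t,z)$ for the trajectory with $Z(0)=z$ and consider only global trajectories. For each $t$, the map $z\mapsto Z(t,z)$ is a measure preserving bijection up to null sets.

\subsection{Encounters}
Fix $c_0=(128A)^{-2}$ and $\Lambda=6/c_0$.

\begin{defi}
An \emph{encounter} of a trajectory is a time $t_0$ at which $Y\cdot W=0$ and $h>\Lambda(|Y|+\sqrt m)$. Its \emph{label} is $(t_0,u,b)$, where $(u,b)$ is defined by $Z(t_0)=(y^0,w^0)(0)$. Its \emph{window} is $I=[t_-,t_+]$ with $t_\pm=t_0\pm c_0|u|$.
\end{defi}

The quantities $\ell,a,q$ refer to this hyperbola, and we put $d(s)=q+|u||s|$. A label determines its trajectory, so functions of $z$ can be regarded as functions of the label. We will use that
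\begin{equation}\label{eq:Klip}
|K(y)-K(y')|+|k_R(y)-k_R(y')|\lesssim\frac{|y-y'|}{\min\{|y|,|y'|\}^3}.
\end{equation}

\begin{lem}\label{lem:enc}
\begin{enumerate}
\item[(i)] The windows of a trajectory are disjoint. In a window,
\[
h\ge\tfrac38|u|^2,\qquad |Y|\ge q,\qquad |Y(t_0+s)|\gtrsim d(s),\qquad\int_I|Y|^{-2}\,dt\lesssim\ell^{-1}.
\]
\item[(ii)] Outside its windows, a trajectory lies in the slow region $\{|w|^2\le10\Lambda|y|\}$ or in the core $\{|y|\le\sqrt m,\ h\le4\Lambda\sqrt m\}$.
\item[(iii)] Let $M\ge1$ and $q\ge a/M$. Then $q|u|\le\ell\lesssim_Mq|u|$, and for $t_0+s\in I$,
\[
|Y(t_0+s)-y^0(s)|\lesssim_Ms^2,\qquad|W(t_0+s)-w^0(s)|\lesssim_M|s|,\qquad|Y(t_0+s)|\lesssim_Md(s).
\]
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Step 1.} Suppose that $h=\sigma^2/2>\Lambda(|Y|+\sqrt m)$ at a time $t_1$, with $\sigma>0$. We claim that for $|t-t_1|\le2c_0\sigma$,
\begin{equation}\label{eq:local}
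\Big|h-\frac{\sigma^2}2\Big|\le\frac{\sigma^2}8,\qquad A|Y|\le\frac{\sigma^2}8,\qquad\frac d{dt}(Y\cdot W)\ge\frac12|W|^2\ge\frac38\sigma^2+\frac m{|Y|}.
\end{equation}
Consider a subinterval containing $t_1$ on which the first two bounds hold. There the third follows from \eqref{eq:virial}. Also $|Y|^2|W|^2=2h|Y|^2+2m|Y|\le\sigma^6$, because $m\le\sigma^4$. Hence $\int|W|^2\,dt\le4\sigma^3$, and
\[
A\int|W|\,dt\le4A\sqrt{c_0}\,\sigma^2=\sigma^2/32 .
\]
This improves the first two bounds to $\sigma^2/16$, and \eqref{eq:local} follows by continuity.

\textit{Step 2.} Apply \eqref{eq:local} at an encounter, with $\sigma=|u|$. Then $Y\cdot W$ has no other zero within $2c_0|u|$ of $t_0$. Applied to the longer of two windows, this shows that they are disjoint. Two integrations give $|Y|^2\ge q^2+\frac38|u|^2s^2$. Next let $r=|Y|$. Multiplying the last inequality in \eqref{eq:local} by $Y\cdot W=r\dot r$ and integrating from $t_0$ gives
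\[
(r\dot r)^2\ge\tfrac38\big(|u|^2(r^2-q^2)+2m(r-q)\big).
\]
The bracket is the value of $(r\dot r)^2$ on the Kepler orbit at the same radius. Using $r$ as integration variable on each side of $t_0$, we obtain the integral bound in (i) from \eqref{eq:kepler}.

\textit{Step 3.} Suppose that $h=\sigma^2/2>2\Lambda(|Y|+\sqrt m)$ at $t_1$. Then $|Y\cdot W|\le\sigma^3/\Lambda$ at $t_1$. By \eqref{eq:local}, $Y\cdot W$ vanishes at a time $t_0$ with $|t_0-t_1|\le c_0\sigma/2$, and $|Y(t_0)|\le|Y(t_1)|$, $h(t_0)\ge\frac34h(t_1)$. So $t_0$ is an encounter whose window contains $t_1$. Outside the windows we therefore have $h\le2\Lambda(|Y|+\sqrt m)$. The cases $|Y|>\sqrt m$ and $|Y|\le\sqrt m$ give (ii).

\textit{Step 4.} The first claim in (iii) follows from \eqref{eq:kepler}. For $s\ge0$ let $\omega(s)$ be the maximum of $|W(t_0+s')-w^0(s')|$ over $|s'|\le s$. By (i), \eqref{eq:kepler} and \eqref{eq:Klip},
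\[
\omega(s)\le As+C\int_0^s\frac{ms'}{d(s')^3}\,\omega(s')\,ds',\qquad\int_0^\infty\frac{ms}{d(s)^3}\,ds=\frac a{2q}\le\frac M2 .
\]
Gr\"onwall's lemma gives the bounds on $W-w^0$ and $Y-y^0$. The last bound follows from them, since $|w^0|\le\ell/q\lesssim_M|u|$ and $|s|\le|u|$.
\end{proof}

For a function $\phi$ of the labels, let $S\phi(z)$ be the sum of its values over the encounters of the trajectory $z$. Let $d\mu_0=|u|\,db\,du\,dt_0$.

\begin{lem}[Flux of encounters]\label{lem:flux}
For Borel $\phi\ge0$ we have $\int S\phi\,dz=\int\phi\,d\mu$, where
\[
d\mu=\Big(1+\frac{y^0(0)\cdot G(t_0,y^0(0))}{|u|^2+m/q}\Big)\ind_{\{|u|^2>2\Lambda(q+\sqrt m)\}}\,d\mu_0\le2\,d\mu_0 .
\]
\end{lem}

\begin{proof}
Let $\psi(t,y,w)$ be continuous, with compact support in $\{t\ne0,T,\ y\ne0,\ h>\Lambda(|y|+\sqrt m)\}$. Let $\theta_\eps$ be smooth nondecreasing approximations of the Heaviside function. Since the flow preserves measure,
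\[
\iint\psi(t,Z)\frac d{dt}\theta_\eps(Y\cdot W)\,dt\,dz=\iiint\psi\,\theta_\eps'(y\cdot w)\Big(|w|^2-\frac m{|y|}+y\cdot G\Big)dy\,dw\,dt .
\]
By \eqref{eq:local}, the times that a trajectory spends in $\supp\psi$ are covered by a bounded number of intervals on which $Y\cdot W$ is strictly increasing. So the time integral on the left is bounded uniformly in $\eps$ and $z$, and it converges to the sum of $\psi$ over the encounters. By Lemma \ref{lem:flow}(i) it vanishes for $z$ outside a set of finite measure. Dominated convergence applies. On the right we use the coordinates \eqref{eq:liouville}, in which $\partial_s(y\cdot w)=|w|^2-m/|y|=|u|^2+m/|y|$. The limit is the integral of $\psi|_{s=0}$ against $\mu$. This identifies the two measures, since encounters at $t_0\in\{0,T\}$ occur only for a null set of $z$.
\end{proof}

Fix $U\ge1$, on which constants may now depend. For $m\le R\le1/4$ let
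\[
\cP_R=\{|t_0|\le T+U,\ |u|\le U,\ \ell\le5UR\},\qquad\cP=\cP_{1/4}.
\]
The set $\cP_R$ contains every label with $|u|\le U$ and $q\le4R$ whose window meets $[0,T]$. If $q<a/M$, then $\ell\le2m/(|u|\sqrt M)$ by \eqref{eq:kepler}. Thus \eqref{eq:liouville} gives
\begin{equation}\label{eq:headon}
\int_{\cP\cap\{q<a/M\}}\frac{d\mu_0}\ell\lesssim\frac m{\sqrt M}.
\end{equation}

\begin{lem}\label{lem:sum}
We have $\|S(\ell^{-1}\ind_\cP)\|_{L^{2,\infty}}\lesssim1$ and $\|S(\ell^{-1}\ind_{\cP_R})\|_{L^{3/2}}\lesssim R^{1/3}$. For $\lambda>0$, a Borel set $B\subset\R\times\R^3$ and a function $g(z)$,
\begin{equation}\label{eq:shell}
\int_{\cP\cap\{\lambda/2<\ell\le\lambda\}}\ind_B(t_0,u)\frac{|g|}\ell\,d\mu\lesssim|B|^{1/6}\|g\|_{L^{2,\infty}}.
\end{equation}
\end{lem}

\begin{proof}
Split $\cP$ into the dyadic pieces $\sigma/2<|u|\le\sigma$ with $\sigma\le U$. Since windows are disjoint, a trajectory has at most $C/\sigma$ encounters in one piece. On that piece, $S$ therefore has norm at most $1$ from $L^1(\mu)$ to $L^1$ and at most $C/\sigma$ from $L^\infty(\mu)$ to $L^\infty$. By real interpolation its norm is $\lesssim\sigma^{-1/2}$ on $L^{2,\infty}$ and $\lesssim\sigma^{-1/3}$ on $L^{3/2}$. By \eqref{eq:liouville}, on the same piece,
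\[
\|\ell^{-1}\|_{L^{2,\infty}(\mu)}\lesssim\sigma,\qquad\|\ell^{-1}\ind_{\cP_R}\|_{L^{3/2}(\mu)}\lesssim\sigma^{4/3}R^{1/3}.
\]
Summing over $\sigma$ gives the first two claims.

The labels in one piece with $\ell\le\lambda$ and $(t_0,u)\in B$ have $\mu$-measure $\lesssim\lambda^2\sigma^{-1}\min\{\sigma^3,|B|\}$. Apply \eqref{eq:weak} with $n(z)$ the number of such encounters of $z$. This bounds the left side of \eqref{eq:shell} by
\[
C\|g\|_{L^{2,\infty}}\sum_\sigma\sigma^{-1}\min\{\sigma^3,|B|\}^{1/2}\lesssim|B|^{1/6}\|g\|_{L^{2,\infty}}.\qedhere
\]
\end{proof}

\section{Study of the gravitational field}\label{sec:field}
From now on $A=2\|\bar E\|_{L^\infty}+2$, and constants depend only on $\bar f$, $\bxi$ and $T$. We write
\[
f_1=f-\bar f,\qquad\rho_1=\int f_1\,dv,\qquad E_1=E-\bar E .
\]

\subsection{Stability estimates}
Differentiating $\bar f$ along a trajectory of the full system gives
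\begin{equation}\label{eq:duhamel}
f_1(t,Z(t))=f_1(0,z)-\int_0^t\big(E_1+mK(Y)\big)\cdot\nabla_v\bar f\,d\tau,
\end{equation}
where the integrand is evaluated at $(\tau,Z(\tau))$.

As long as $|E|\le A/2$, we have $|G|\le A$ and $|\dot\xi|\lesssim1$. We can then fix $H_0$ with $\frac12|w|^2+1\le H_0$ on $\supp\bar f$. We take $H$ from Lemma \ref{lem:flow}(i) and fix $U\ge1$ with $\frac38U^2>H$. Let $\Omega$ be the set of trajectories that have $h\le H$ at all times and meet $\{|y|\le1\}$ during $[0,T]$. Their speed is bounded outside the unit ball, so $|\Omega|\lesssim1$. Define
\begin{align*}
g_1(t,z)&=|f_1(0,z)|+\int_0^t\big(|E_1|+m|Y|^{-2}\ind_{\{|Y|>1\}}\big)|\nabla_v\bar f|\,d\tau,\qquad g_1=g_1(T,\cdot),\\
g_2(z)&=\ind_\Omega\min\Big\{1,\ m\int_0^T|Y|^{-2}\ind_{\{|Y|\le1\}}\,dt\Big\}.
\end{align*}
A trajectory that meets $\supp\bar f$ has $h\le H$ at all times, and $f_1$ vanishes along all other trajectories. Since $f_1$ is bounded, \eqref{eq:duhamel} implies
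\begin{equation}\label{eq:pointwise}
|f_1(t,Z(t))|\lesssim g_1(t,z)+g_2(z).
\end{equation}

\begin{pro}\label{pro:stab}
For small $m$, every Lagrangian solution with data \eqref{eq:data} satisfies
\begin{gather}
\|f_1(t)\|_{L^{3/2}}+\|\rho_1(t)\|_{L^{3/2}}+\|E_1(t)\|_{L^3}+\|g_1\|_{L^3}+\|g_2\|_{L^{2,\infty}}\lesssim m,\label{eq:stab}\\
\|E_1(t)\|_{L^\infty}+|\xi-\bxi|+|\dot\xi-\bV|\lesssim m^{3/8}.\label{eq:rough}
\end{gather}
In particular $|E|<A/2$. The same holds, with the same constants, for solutions on $[0,T_1]\subset[0,T]$.
\end{pro}

\begin{proof}
We have $\|E_1(0)\|_{L^\infty}\lesssim m$. By continuity it is enough to prove the estimates on an interval on which $|E|\le A/2$, and we call this interval $[0,T]$ again.

\textit{Step 1. Densities.} By \eqref{eq:data} and Lemma \ref{lem:flow}(i), $|h|\le H$ on the support of $f$. Hence $\rho\lesssim1+(m/|y|)^{1/2}$ by \eqref{eq:vol}, and the velocities are bounded where $|y|\ge m$. It follows that
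\begin{equation}\label{eq:rho}
\|\rho_1\|_{L^p}\lesssim\|f_1\|_{L^p}+m^{3/p},\qquad1\le p\le4 .
\end{equation}

\textit{Step 2. The bound on $g_2$.} Let
\[
J_R(z)=\int_0^T|Y|^{-2}\,\ind_{\{|W|^2\le10\Lambda|Y|,\ |Y|\le4R\}}\,dt .
\]
By Minkowski's inequality and the preservation of measure,
\begin{equation}\label{eq:slow}
\|J_R\|_{L^{11/5}}\lesssim\Big(\int_0^{4R}r^{7/2-22/5}\,dr\Big)^{5/11}\lesssim R^{1/22}.
\end{equation}
A trajectory that visits the core during $[0,T]$ either starts in $\{h\le-\sqrt m\}$ or meets $\{|y|\le\sqrt m,\ |h|\le4\Lambda\sqrt m\}$. Here we use that $h\le-\sqrt m$ forces $|y|\le\sqrt m$. By \eqref{eq:vol} and Lemma \ref{lem:flow}(ii), these trajectories have measure $\lesssim m^2$. On the other trajectories in $\Omega$, Lemma \ref{lem:enc} gives
\[
g_2\lesssim mJ_{1/4}+mS(\ell^{-1}\ind_\cP).
\]
Lemma \ref{lem:sum}, \eqref{eq:slow} and $|\Omega|\lesssim1$ now give $\|g_2\|_{L^{2,\infty}}\lesssim m$, and hence $\|g_2\|_{L^{3/2}}\lesssim m$.

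\textit{Step 3. Conclusion.} By \eqref{eq:background}, \eqref{eq:data} and H\"older's inequality,
\[
\|g_1(t)\|_{L^{3/2}}+\|g_1(t)\|_{L^3}\lesssim m+\int_0^t\|E_1\|_{L^3}\,d\tau .
\]
The Hardy--Littlewood--Sobolev inequality gives $\|E_1\|_{L^3}\lesssim\|\rho_1\|_{L^{3/2}}$. With \eqref{eq:pointwise}, \eqref{eq:rho} and Gr\"onwall's lemma we obtain \eqref{eq:stab}. Since $f_1$ is bounded, $\|f_1\|_{L^4}\lesssim m^{3/8}$. Therefore
\[
\|E_1\|_{L^\infty}\lesssim\|\rho_1\|_{L^{3/2}}+\|\rho_1\|_{L^4}\lesssim m^{3/8}.
\]
The rest of \eqref{eq:rough} follows because $\bar E$ is Lipschitz.
\end{proof}

\subsection{Existence}
\begin{pro}\label{pro:exist}
For small $m$ and data \eqref{eq:data} there is a Lagrangian solution on $[0,T]$.
\end{pro}

\begin{proof}
We work in the variables $(y,w)$. Let
\[
n(y)=\|\bar f(0)\|_{L^\infty}\,\big|\{w:|h|\le H\}\big|\lesssim1+(m/|y|)^{1/2}.
\]
Let $\mathcal X$ be the set of continuous fields $\cE$ on $[0,T]\times\R^3$ such that, for each $t$, we have $\cE(t)=K*\varrho$ for some $0\le\varrho\le n$ of mass at most $\|\bar f(0)\|_{L^1}$. These densities are bounded in $L^1\cap L^4$. So $\mathcal X$ is convex and closed under locally uniform convergence. Its elements are uniformly bounded, uniformly H\"older continuous in $y$, and locally log-Lipschitz in $y\ne0$.

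Given $\cE\in\mathcal X$, let $G$ be the projection of $\cE(t,y)-\cE(t,0)$ onto the closed ball of radius $A$. Transport $f(0)$ by \eqref{eq:char} and let $\tilde\varrho$ be the resulting density. By Lemma \ref{lem:flow}, $\tilde\varrho\le n$ and the mass is conserved. By \eqref{eq:action}, $|Y(t)-Y(t')|\lesssim|t-t'|^{1/2}$ on the support. Since $K$ is the sum of a bounded Lipschitz function and a function that is arbitrarily small in $L^{4/3}$, the fields $K*\tilde\varrho$ are equicontinuous in $t$ with values in $C_b$. Thus $\cE\mapsto K*\tilde\varrho$ maps $\mathcal X$ into a relatively compact subset of itself.

This map is continuous. Indeed, if $\cE_j\to\cE$, almost every trajectory converges, because the limiting trajectory is unique and avoids $y=0$. Then the densities converge weakly in $L^{3/2}$ and $L^4$, and the fields converge.

The Schauder--Tychonoff theorem gives a fixed point. Define $\xi$ by $\ddot\xi=\cE(t,0)$ and \eqref{eq:data}. On the largest interval $[0,T_1]$ on which $|\cE|\le A/2$, the projection has no effect and we have a Lagrangian solution. Proposition \ref{pro:stab} shows that $T_1=T$.
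\end{proof}

\subsection{The linear response}
\begin{lem}\label{lem:lin}
Equation \eqref{eq:lin} has a unique distributional solution $\gamma\in L^\infty_tL^{3/2}_{x,v}$ with bounded velocity support. For any sequence of Lagrangian solutions with $m\to0$ we have $\rho_1/m\rightharpoonup\rho_\gamma$ in $L^{3/2}([0,T]\times\R^3)$.
\end{lem}

\begin{proof}
The function $\gamma_m=f_1/m$ satisfies, in the sense of distributions,
\[
\big(\partial_t+v\cdot\nabla_x+\bar E\cdot\nabla_v\big)\gamma_m+B_m\cdot\nabla_v\bar f=-\nabla_v\cdot(B_mf_1),\qquad B_m=E_1/m+K(x-\xi).
\]
The field $B_m$ is bounded in $L^\infty_tL^{4/3}_{\rm loc}$ and $f_1\to0$ in $L^\infty_tL^4$, so the right side tends to zero. Also $\gamma_m(0)\to0$ in $L^{3/2}$. By Step 1 of Proposition \ref{pro:stab}, the part of $\gamma_m$ in $\{|y|<m\}$ and its density are $O(m)$ in $L^{3/2}$, and the remaining part has uniformly bounded velocity support. By \eqref{eq:stab}, a subsequence of $\gamma_m$ converges weakly to a solution of \eqref{eq:lin}, and the densities converge weakly as well.

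If $\gamma$ is the difference of two solutions, Duhamel's formula along the background flow and the inequalities in Step 3 of Proposition \ref{pro:stab} give $\|\gamma(t)\|_{L^{3/2}}\lesssim\int_0^t\|\gamma\|_{L^{3/2}}\,d\tau$. This proves uniqueness, and with it convergence of the whole sequence.
\end{proof}

\section{The force on the point mass}\label{sec:force}
Fix $t_*\in[0,T]$, $M\ge1$ and $2\sqrt m\le R\le1/4$. All estimates will be uniform in $t_*$. We have $P_m(t_*)=\int_0^{t_*}E_1(t,\xi(t))\,dt=P^{\rm in}+P^{\rm out}$, where
\[
P^{\rm in}=\iint_0^{t_*}k_R(Y)\,f_1(t,Z)\,dt\,dz,\qquad P^{\rm out}=\int_0^{t_*}\!\!\int\big((1-\chi_R)K\big)(\xi-x)\,\rho_1\,dx\,dt .
\]
We split $P^{\rm in}=P^{\rm win}+P^{\rm rest}$ according to whether or not $t$ lies in a window of the trajectory.

\subsection{Slow and bound stars}
\begin{lem}\label{lem:rest}
We have $|P^{\rm rest}|\lesssim mR^{1/22}$.
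\end{lem}

\begin{proof}
Let $0\le\psi(h)\le1$ be smooth, equal to $1$ for $h\le-2\sqrt m$ and to $0$ for $h\ge-\sqrt m$, with $|\psi'|\lesssim m^{-1/2}$. By Lemma \ref{lem:enc}(ii), the part of $P^{\rm rest}$ with weight $1-\psi$ comes from the slow region and from $\{|y|\le\sqrt m,\ |h|\le4\Lambda\sqrt m\}$. By \eqref{eq:pointwise}, \eqref{eq:stab}, \eqref{eq:slow} and \eqref{eq:vol}, it is bounded by a constant times
\[
\|J_R\|_{L^{11/5}}\|g_1+g_2\|_{L^{11/6}(\Omega)}+\int_0^{\sqrt m}\sqrt m\,(m/r)^{1/2}\,dr\lesssim mR^{1/22}+m^{5/4}.
\]

Where $\psi\ne0$ the trajectory is not in a window, and $k_R=-K$. We treat $f$ and $\bar f$ separately there. Along trajectories,
\[
m\psi K(Y)=\frac d{dt}(\psi W)-\psi G-\psi'\,(W\cdot G)\,W .
\]
Since $f$ is bounded and constant along trajectories, \eqref{eq:vol} gives
\[
\Big|\int_0^{t_*}\!\!\iint\psi Kf\,dy\,dw\,dt\Big|\lesssim\frac1m\iint_{\{h\le-\sqrt m\}}\Big(1+|w|+\frac{|w|^2}{\sqrt m}\Big)dy\,dw\lesssim m^{5/4}.
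\]
Since $\psi K$ is odd in $y$, we may subtract from $\bar f$ its value at $y=0$. Its contribution is thus $\lesssim\iint_{\{h\le-\sqrt m\}}|y|^{-1}\,dy\,dw\lesssim m^{7/4}$. Finally, $m^{1/4}\le R^{1/2}$.
\end{proof}

\subsection{Single encounters}
Let $t\in[0,t_*]$ lie in a window $I$. We separate in \eqref{eq:duhamel} the action of the point mass during this window. It contributes to $P^{\rm win}$ through
\[
Q=-m\int_{I\cap[0,t_*]}k_R(Y(t))\int_{I\cap[0,t]}K(Y)\cdot\nabla_v\bar f\,d\tau\,dt .
\]
By \eqref{eq:duhamel}, the integral of $mK(Y)\cdot\nabla_v\bar f$ over any subinterval of $[0,T]$ is $O(1)$. The remaining terms in \eqref{eq:duhamel} are therefore $\lesssim g_1+g_-$, where
\[
g_-=\min\Big\{1,\ m\int_{[0,T]\cap(-\infty,t_-]}|Y|^{-2}\ind_{\{|Y|\le1\}}|\nabla_v\bar f|\,d\tau\Big\}\lesssim g_2 .
\]
Only labels in $\cP_R$ contribute, by Lemma \ref{lem:enc}(i) and the choice of $U$. Lemma \ref{lem:flux} gives
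\begin{equation}\label{eq:split}
\Big|P^{\rm win}-\int_{\cP_R}Q\,d\mu\Big|\lesssim\cM_R:=\int_{\cP_R}j\,(g_1+g_-)\,d\mu,\qquad j:=\int_{I\cap[0,T]}\frac{dt}{|Y|^2}\lesssim\frac1\ell .
\end{equation}

\begin{lem}\label{lem:single}
We have
\[
\Big|\int_{\cP_R}Q\,d\mu-4\pi m\int_0^{t_*}\!\!\int F_t(u)\frac u{|u|^3}\log\frac{R|u|^2}m\,du\,dt\Big|\le m\big(CM^{-1/2}+C_MR^{1/4}\big).
\]
\end{lem}

\begin{proof}
Let $\tilde F_t(u)=\bar f(t,\xi(t),\dot\xi(t)+u)$. For $t_0\in[0,t_*]$ define
\[
Q^0=\int_\R k_R(y^0)\big(\tilde F_{t_0}(u)-\tilde F_{t_0}(w^0)\big)\,ds,
\]
and put $Q^0=0$ for other $t_0$. Since $|w^0|\ge|u|$, this function vanishes outside $\cP_R$. By Lemma \ref{lem:wake} and \eqref{eq:rough}, $\int Q^0\,d\mu_0$ equals the asserted main term up to an error
\[
O\big(m(m/R)^{1/4}+m^{11/8}|\log m|\big)=O(mR^{1/4}).
\]
It remains to compare $\int Q\,d\mu$ with $\int Q^0\,d\mu_0$. By Lemma \ref{lem:enc}(i), \eqref{eq:kepler} and the $O(1)$ bound above,
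\begin{equation}\label{eq:Qbound}
|Q|+|Q^0|\lesssim\ell^{-1}\min\{1,m/\ell\}.
\end{equation}
Let $\eps=(\ell/|u|^3)^{1/2}\ge(q/|u|^2)^{1/2}$ and $\Delta=\dist(t_0,\{0,t_*\})$. By \eqref{eq:liouville},
\begin{equation}\label{eq:epsint}
\int_{\cP_R}\frac{m\eps}{\ell^2}\big(1+\Delta^{-1/2}\big)\,d\mu_0\lesssim m\int_0^{5UR}\frac{d\ell}{\sqrt\ell}\int_0^U\frac{d\sigma}{\sqrt\sigma}\lesssim m\sqrt R .
\end{equation}

\textit{Step 1. The measures.} Suppose that $|u|^2>4\Lambda\sqrt m$. If the indicator function in Lemma \ref{lem:flux} vanishes, then $|u|^2\le4\Lambda q$ and $\eps\gtrsim1$. If it does not, then $|1-d\mu/d\mu_0|\le Aq/|u|^2\le1$. In both cases $|1-d\mu/d\mu_0|\lesssim\eps$. On $\{|u|^2\le4\Lambda\sqrt m\}$ the integral of \eqref{eq:Qbound} is $O(m^{3/2}|\log m|)$. With \eqref{eq:epsint} we get
\[
\Big|\int Q^0\,d\mu-\int Q^0\,d\mu_0\Big|\lesssim m\sqrt R .
\]

\textit{Step 2. The integrands.} The labels with $q<a/M$ contribute $O(m/\sqrt M)$, by \eqref{eq:Qbound} and \eqref{eq:headon}. Let $q\ge a/M$. With $t=t_0+s$ we can write
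\[
Q=-m\iint_{s'<s}\alpha(s)\beta(s')\,ds'\,ds,\qquad Q^0=-m\iint_{s'<s}\alpha^0(s)\beta^0(s')\,ds'\,ds,
\]
where
\begin{align*}
(\alpha,\beta)&=\ind_{I\cap[0,t_*]}(t)\,\big(k_R(Y),\ K(Y)\cdot\nabla_v\bar f\big),\\
(\alpha^0,\beta^0)&=\ind_{[0,t_*]}(t_0)\,\big(k_R(y^0),\ K(y^0)\cdot\nabla\tilde F_{t_0}(w^0)\big).
\end{align*}
All four functions are $O(d^{-2})$, so their $L^1$ norms are $\lesssim_M1/\ell$. We claim that
\begin{equation}\label{eq:diff}
|\alpha-\alpha^0|+|\beta-\beta^0|\lesssim_M\frac{1+\Delta^{-1}}{|u|^2\,d}.
\end{equation}
If $|s|>c_0|u|$ or $|s|\ge\Delta$, this follows from the bound $O(d^{-2})$, since then $d\ge c_0|u|^2$ or $d\ge|u|\Delta$. Otherwise the two indicator functions agree. Lemma \ref{lem:enc}(iii), \eqref{eq:Klip} and the Lipschitz continuity of $\nabla_v\bar f$ then bound the left side by $C_M(s^2d^{-3}+(|s|+d)d^{-2})$. Since $|s|\le d/|u|$ and $|u|\le U$, this proves \eqref{eq:diff}.

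The geometric mean of \eqref{eq:diff} and the bound $O(d^{-2})$ is $C_M(1+\Delta^{-1/2})|u|^{-1}d^{-3/2}$. Its integral in $s$ is
\[
\lesssim_M(1+\Delta^{-1/2})\,q^{-1/2}|u|^{-2}\lesssim_M(1+\Delta^{-1/2})\,\eps/\ell .
\]
Hence $|Q-Q^0|\lesssim_Mm\eps\ell^{-2}(1+\Delta^{-1/2})$, and \eqref{eq:epsint} finishes the proof.
\end{proof}

\subsection{Repeated encounters}
\begin{lem}\label{lem:memory}
\begin{enumerate}
\item[(i)] We have $\cM_{1/4}\lesssim m|\log m|$.
\item[(ii)] If $\bxi$ is non-recurrent, then $\cM_{1/4}=o(m|\log m|)$.
\item[(iii)] If $\bxi$ is strongly non-recurrent, there is $\kappa>0$ such that $\cM_R\le m(CM^{-1/2}+C_MR^\kappa)$.
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Step 1. Reductions.} By Lemma \ref{lem:sum} and \eqref{eq:stab}, the term with $g_1$ is
\[
\lesssim\|g_1\|_{L^3}\|S(\ell^{-1}\ind_{\cP_R})\|_{L^{3/2}}\lesssim mR^{1/3}.
\]
In the term with $g_-\le1$, the labels with $q<a/M$ contribute $O(m/\sqrt M)$ and those with $\ell\le m^2$ contribute $O(m^2)$. We split the others into dyadic shells $\lambda/2<\ell\le\lambda$ with $m^2\le\lambda\le5UR$. On each shell we put $\delta=\lambda^{1/8}$, so that $m\le\delta^4$.

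If $|Y|>\delta$ at all times in $[0,T]$ up to $t_-$, then $g_-\lesssim m\delta^{-2}$. Such labels contribute $O(m\lambda^{3/4})$. If $|u|^2\ge\delta$ and $t_0>T+\delta$, then $j\lesssim(|u|^2\delta)^{-1}\le\delta^{-2}\lesssim\lambda^{3/4}/\ell$. By \eqref{eq:shell} with $g=g_2$, these labels also contribute $O(m\lambda^{3/4})$. We claim that all remaining labels in the shell satisfy
\begin{equation}\label{eq:B}
(t_0,u)\in\sN_{C_M\delta}\cup\{|u|^2\le C_M\delta\}\cup\{T\le t_0\le T+\delta\}.
\end{equation}

\textit{Step 2. Proof of \eqref{eq:B}.} We may assume that $t_0\le T$ and $|u|^2\ge U\delta/c_0$. Then $t_1=t_0-\delta$ lies in the window. There is a last time $\tau\in[0,t_-]$ with $|Y(\tau)|\le\delta$. By Lemma \ref{lem:enc}(iii) and \eqref{eq:kepler},
\[
|Y(t_1)|\lesssim_M\frac\lambda{|u|}+\delta\lesssim\delta,\qquad|W(t_1)-u|\lesssim_M\delta+\frac m{|u|^2\delta}\lesssim\delta .
\]
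Consider the background characteristic through $(\bxi(t_0),\bV(t_0)+u)$ at time $t_0$. By these bounds and \eqref{eq:rough}, at time $t_1$ our trajectory is within $C_M\delta$ of it, in the original variables $(x,v)$. Moreover,
\[
\int_\tau^{t_1}\big(|E_1|+m|Y|^{-2}\big)\,dt\lesssim m^{3/8}+\frac m{\delta^2}+\frac m{|u|^2\delta}\lesssim\delta .
\]
Here we used $|Y|>\delta$ on $(\tau,t_-]$ and Lemma \ref{lem:enc}(i) on $[t_-,t_1]$. Since $\bar E$ is Lipschitz, the two curves stay within $C_M\delta$ of each other back to time $\tau$. Hence $D(\tau;t_0,u)\lesssim_M\delta$.

If $\tau\le t_0-1/\Gamma$, then $(t_0,u)\in\sN_{C_M\delta}$. Otherwise \eqref{eq:sturm} gives $D\ge\frac12|u|(t_0-\tau)\ge\frac12c_0|u|^2$, so that $|u|^2\lesssim_M\delta$. This proves \eqref{eq:B}.

\textit{Step 3. Proof of (i) and (iii).} We apply \eqref{eq:shell} with $g=g_2$ and sum over the shells:
\begin{equation}\label{eq:Msum}
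\cM_R\lesssim\frac m{\sqrt M}+mR^{1/3}+C_M\,m\sum_{m^2\le\lambda\le5UR}\Big(\big|\sN_{C_M\delta}\cap\{|u|\le U\}\big|+\delta\Big)^{1/6}.
\end{equation}
The sum has $O(|\log m|)$ bounded terms, so the choice $M=1$ gives (i). Under strong non-recurrence the terms are bounded by $C_M\lambda^\kappa$ for some $\kappa>0$, which gives (iii).

\textit{Step 4. Proof of (ii).} Take $M=1$ and $\eta=|\log m|^{-1/2}$. The set $\{g_2>\eta\}$ has measure $\lesssim(m/\eta)^2$. By \eqref{eq:weak} and Lemma \ref{lem:sum}, its encounters contribute $O(m/\eta)$ to $\int jg_-\,d\mu$.

Consider a label from Step 2 with $g_2\le\eta$ and $g_-\ne0$. Its trajectory meets $\supp\bar f$, belongs to $\Omega$, and satisfies $\int_0^T(|E_1|+m|Y|^{-2})\,dt\lesssim\eta$. The support of $\bar f$ is invariant under the background flow, so the trajectory stays within $C\eta$ of it. The comparison at time $t_1$ in Step 2 then shows that $(t_0,u)\in\sS_{C(\eta+\delta)}$.

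At the cost of $O(m/\eta)$ we may thus replace $\sN_{C\delta}$ in \eqref{eq:Msum} by $\sN_{C\delta}\cap\sS_{C(\eta+\delta)}$. As $\delta,\eta\to0$ these sets have finite measure and decrease to $\sN_0\cap\sS_0$, so their measure tends to zero. The sum is therefore $o(|\log m|)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Existence and the bounds on $f-\bar f$ and $E-\bar E$ are Propositions \ref{pro:exist} and \ref{pro:stab}. Define
\[
p_m(t)=\frac{P_m(t)}m-4\pi\int_0^t\!\!\int F_s(u)\frac u{|u|^3}\log\frac{|u|^2}m\,du\,ds .
\]
Lemmas \ref{lem:rest} and \ref{lem:single} and \eqref{eq:split} give
\begin{equation}\label{eq:final}
\Big|p_m(t_*)-\frac{P^{\rm out}}m-\log R\int_0^{t_*}\cC\,dt\Big|\le\frac C{\sqrt M}+C_MR^{1/22}+C\frac{\cM_R}m .
\end{equation}
Since $(1-\chi_R)K\in L^3$, \eqref{eq:stab} gives $|P^{\rm out}|\lesssim m/R$. With $M=1$ and $R=1/4$ we obtain
\[
\Big|P_m(t)-m\log\frac1m\int_0^t\cC\,ds\Big|\lesssim m+\cM_{1/4}.
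\]
Lemma \ref{lem:memory} now gives (ii) and the bound on $P_m$ in (i). The bounds on $\xi-\bxi$ and $\dot\xi-\bV$ follow from \eqref{eq:P} and Gr\"onwall's lemma.

For (iii), fix $R$ and $M$ and take any sequence of solutions with $m\to0$. By Lemma \ref{lem:lin} and \eqref{eq:rough},
\[
\frac{P^{\rm out}}m+\log R\int_0^{t_*}\cC\,dt\longrightarrow\cR_R(t_*).
\]
The convergence is uniform in $t_*$, because these functions are uniformly Lipschitz. Thus \eqref{eq:final} and Lemma \ref{lem:memory}(iii) give, for some $\kappa>0$,
\[
\limsup_{m\to0}\|p_m-\cR_R\|_{C([0,T])}\le CM^{-1/2}+C_MR^\kappa .
\]
The right side is as small as we wish for large $M$ and all sufficiently small $R$. So $\cR_R$ is Cauchy as $R\to0$, and $p_m$ converges to its limit $\cR$. This is \eqref{eq:twoterm}. The error is uniform in the data and the solution because the sequence was arbitrary. \qed

\appendix
\section{Non-recurrent orbits}\label{sec:app}

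\begin{proof}[Proof of Proposition \ref{pro:rec}]
(i) By \eqref{eq:sturm}, $\sN_\delta\subset\{|u|\le C\delta\}$.

\smallskip
(ii) Fix $t$ and let $x=\bxi(t)\ne0$. The test orbit lies in a plane through the origin. If $v$ is not in this plane, the orbit through $(x,v)$ can meet the plane only on the line $\R x$. The polar angle of $\bxi$ is strictly monotone, so $\bxi(\tau)\in\R x$ for only finitely many $\tau\in[0,t)$. For each of these times the map
\begin{equation}\label{eq:map}
v\mapsto\bar X(\tau;t,x,v)
\end{equation}
is real analytic. It is unbounded because $\bar E$ is bounded. Its level sets are therefore null, and $|\sN_0|=0$.

For the rate we may assume $T>1/\Gamma$. On the compact set $\{1/\Gamma\le t\le T,\ |u|\le U\}$ the function $D_*(t,u)=\min_{0\le\tau\le t-1/\Gamma}D(\tau;t,u)$ is continuous and subanalytic. We use two facts from \cite{BM}. First, by the \L ojasiewicz inequality, such a function satisfies $D_*\ge c\dist(\cdot,D_*^{-1}(0))^N$ for some $c,N>0$. Second, by the uniformization theorem, a compact subanalytic set is the image of a compact analytic manifold of the same dimension under an analytic map. The null set $D_*^{-1}(0)\subset\R^4$ has dimension at most three, so its $r$-neighborhood has measure $O(r)$ for $r\le1$. Hence $|\sN_\delta\cap\{|u|\le U\}|\lesssim\delta^{1/N}$.

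\smallskip
(iii) Up to a null set, only velocities in the open ball $\{\frac12|v|^2+\phi(|x|)<e_0\}$ matter. Their orbits remain in $\{\phi<e_0\}$. There the potential solves $\Delta\phi=c'(e_0-\phi)^{k+3/2}$ and is real analytic. As in (ii), it suffices to show that \eqref{eq:map} is not constant on this ball.

Suppose that it is, and let $s=t-\tau$. Take $v\ne0$ in the ball parallel to $x$, so that the star oscillates on a line through the center. Comparing $v$ with $-v$ and reversing time, we see that the star has the same position at the times $t\pm s$. Its velocities at these times are thus equal or opposite. If they were opposite, the motion would be even about $t$, which would force $v=0$. So $2s$ is a multiple of the period for all these $v$.

The period at amplitude $r$ is
\[
4\int_0^1\Big(2\int_\sigma^1\frac{\phi'(\sigma'r)}{\sigma'r}\,\sigma'\,d\sigma'\Big)^{-1/2}d\sigma .
\]
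The function $\phi'(r)/r$ is a multiple of the mean density in the ball of radius $r$, which is strictly decreasing. The period is therefore continuous and strictly increasing in the amplitude. This is a contradiction.

\smallskip
(iv) Fix $(t,x)$ and write $X_v(\tau)=\bar X(\tau;t,x,v)$. Call $\tau\in[0,t)$ conjugate for $v$ if $\det\partial_vX_v(\tau)=0$. Since $\nabla\bar E$ is symmetric, the Morse index theorem shows that each $v$ has a finite number $n(v)$ of conjugate times. Define a finite measure on $[0,t)\times\R^3$ by
\[
\nu(B)=\int\frac{\#\{\tau\text{ conjugate for }v:\ (\tau,X_v(\tau))\in B\}}{1+n(v)}\,e^{-|v|^2}\,dv .
\]
By assumption $\nu$ has no atoms. By \eqref{eq:sturm}, the graphs of two different orbits $X_{v'}$ meet in finitely many points. Hence the graph of $X_{v'}$ is $\nu$-null for all but countably many $v'$.

Fix such a $v'$. The set of $v$ for which $X_v$ meets $X_{v'}$ at a time conjugate for $v$ is null, by the definition of $\nu$. The set of $v$ for which they meet at a non-conjugate time $\tau<t$ is covered by countably many $C^1$ curves, by the implicit function theorem. So almost no orbit through $(t,x)$ has met $X_{v'}$ before time $t$. This holds for almost every $(t,x,v')$. The background flow preserves measure, so Fubini's theorem gives $|\sN_0|=0$ for almost every initial datum of the test orbit.
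\end{proof}

\end{document}
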